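\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\numberwithin{equation}{section}
\newcommand{\mK}{{\mathbb K}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\mW}{{\mathbb W}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\wmW}{\widehat{\mW}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\e}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\wF}{\widehat{F}}

\begin{document}

\title{The minimal set of a Kuperberg flow without generic hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this work, we compare the minimal set $\Sigma$ of a Kuperberg flow with the closure $\fM$ of the orbit of the Reeb cylinder. We show that $\Sigma=\fM$ for every choice of the insertion maps, provided the vertical speed of the Wilson flow on the Reeb cylinder vanishes to finite order at the periodic orbits. This includes all real analytic choices. We then show that the proviso cannot be removed, by constructing a $C^\infty$ Kuperberg flow whose minimal set is one-dimensional. This answers a question of Krystyna Kuperberg. It also gives, on every closed $3$-manifold, a $C^\infty$ flow without fixed points or periodic orbits whose minimal sets all have dimension one.
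\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Seifert asked in 1950 whether a flow on $\mS^3$ without fixed points must have a closed orbit \cite{Seifert}. Wilson \cite{Wilson} introduced plugs, and used them to produce flows with only finitely many closed orbits. These orbits were removed by Schweitzer \cite{Schweitzer} in class $C^1$, by Harrison \cite{Harrison} in class $C^2$, and by K.~Kuperberg \cite{Kuperberg} in class $C^\infty$. The plugs of Schweitzer and Harrison are built around one-dimensional minimal sets which are chosen in advance. The Kuperberg Plug $\mK$ is obtained by inserting a Wilson Plug into itself. It has a unique minimal set $\Sigma$, whose nature has to be deduced from the construction.

The Wilson vector field has the form $g(r,z)\,\partial_z+f(r,z)\,\partial_\theta$. Its two periodic orbits $\{r=2,\ z=\pm1\}$ bound an invariant annulus, the \emph{Reeb cylinder}. The closure of the orbit of this cylinder under the Kuperberg flow is denoted by $\fM$, and one always has $\Sigma\subset\fM$. Examples with $\Sigma=\fM$ were given by Ghys \cite{Ghys} and by G.~and K.~Kuperberg \cite{KK}. The most general result so far is due to Hurder and Rechtman \cite[Theorems~1.3 and 17.1]{HR}: the equality holds for \emph{generic} Kuperberg flows. These are the flows for which $g$ has positive definite Hessian at $(2,\pm1)$, and which satisfy further monotonicity and convexity conditions on $g$ and on the insertion maps \cite[Hypotheses~12.1, 12.2 and 17.2]{HR}. The fine structure of generic minimal sets is studied in \cite{HR,Ingebretson}.

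In the other direction, \cite[Theorem~19]{KK} gives a piecewise linear plug with a one-dimensional minimal set. It is conjectured in the introduction of \cite{HR} that $\Sigma\neq\fM$ can also occur for a smooth flow. Kuperberg's question, whether $\Sigma$ is two-dimensional for every smooth Kuperberg flow, is Problem~4.1 of the survey \cite{Dreams}. That survey also lists as unknown whether $\Sigma=\fM$ persists when $g$ vanishes to higher order. We settle these three questions.

\begin{defn}\label{def-order}
A Kuperberg flow has \emph{finite order} if the Taylor series of $z\mapsto g(2,z)$ at $z=-1$ is not zero.
\end{defn}

This condition does not involve the insertion maps. It holds for generic flows, and it holds whenever $g$ is real analytic near $(2,-1)$.

\begin{thm}\label{thm-finite}
If a Kuperberg flow has finite order, then $\Sigma=\fM$. In particular, $\Sigma$ has dimension two.
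\end{thm}

Without the finite order condition, both conclusions fail.

\begin{thm}\label{thm-flat}
There exist $C^\infty$ Kuperberg flows of each of the following two kinds:
\begin{enumerate}
\item $\Sigma$ has dimension one, and is locally the product of an interval with a compact totally disconnected set;
\item $\Sigma$ has dimension two, and $\Sigma\neq\fM$.
\end{enumerate}
\end{thm}

Aperiodic flows on $\mS^3$ having only one-dimensional minimal sets were known in the classes $C^1$, $C^2$ and PL; see \cite[Table~1]{KK}. Theorem~\ref{thm-flat} yields smooth ones.

\begin{cor}\label{cor-global}
Every closed $3$-manifold carries a $C^\infty$ flow without fixed points or periodic orbits, all of whose minimal sets have dimension one.
\end{cor}

Theorem~1.3 of \cite{HR} also identifies $\fM$ with the non-wandering set $\Omega$ of a generic flow. We do not study the inclusion $\Omega\subset\fM$ here. Wherever that inclusion is known, Theorem~\ref{thm-finite} gives $\Sigma=\Omega=\fM$.

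As in \cite{Ghys,KK,HR}, the equality $\Sigma=\fM$ is obtained by showing that one orbit accumulates on the whole Reeb cylinder. We deduce this from a stronger fact: the radii visited by that orbit are dense in an interval $(2,2+a_0)$. A gap in the set of radii is pulled back towards $r=2$ with no loss of relative width, which eventually is impossible. Two familiar ideas enter here. One is a covering argument of the kind used for the blenders of Bonatti and D\'{\i}az \cite{BD}. The other is the control of distortion for maps near the identity, as in the theorems of Denjoy and Duminy \cite[Chapter~3]{Navas}. For Theorem~\ref{thm-flat}, we match the insertions to the Wilson flow so that the visited radii stay near a discrete sequence.

The paper is organized as follows. Section~\ref{sec-plug} recalls the plug and describes its special orbits. Section~\ref{sec-gaps} reduces Theorem~\ref{thm-finite} to a statement about gaps, which is proved in Sections~\ref{sec-scaling} and \ref{sec-flatins}. The examples are constructed in Section~\ref{sec-model}. Theorem~\ref{thm-flat} and Corollary~\ref{cor-global} are proved in Section~\ref{sec-minimal}.

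\section{The Kuperberg plug and its special orbits}\label{sec-plug}

In this section, we recall the construction, following \cite[Sections~2 and 3]{HR}, and express the return of orbits to the insertions in local coordinates. A smooth function is called \emph{flat} at a point if its Taylor series there is zero.

The Wilson Plug is $\mW=[1,3]\times\mS^1\times[-2,2]$, with coordinates $(r,\theta,z)$ and a smooth vector field
\[
\cW=g(r,z)\,\partial_z+f(r,z)\,\partial_\theta
\]
which is vertical near the boundary. The function $g\geq0$ is even in $z$ and vanishes only at $(2,\pm1)$. The function $f$ is odd in $z$, non-negative for $z\leq0$, and positive at $(2,-1)$. The periodic orbits are $\cO_i=\{r=2,\ z=(-1)^i\}$ for $i=1,2$, and the Reeb cylinder is $\cR=\{r=2,\ |z|\leq1\}$. If $r>2$ or $z<-1$, the orbit of $(r,\theta,-2)$ reaches height $z$ at the angle $\theta+\beta(r,z)$, where
\[
\beta(r,z)=\int_{-2}^z\frac{f(r,u)}{g(r,u)}\,du .
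\]
For $r>2$ we have $\beta(r,z)=\beta(r,-z)$.

One chooses disjoint disks $L_1,L_2\subset[1,3]\times\mS^1$, and embeddings $\sigma_i\colon L_i\times[-2,2]\to\mW$ satisfying conditions (K1)--(K8) of \cite[Section~3]{HR}. In particular, the images are disjoint, $\sigma_i$ maps vertical segments to arcs of $\cW$-orbits, and it maps horizontal slices to disks transverse to $\cW$. The image of $\sigma_i$ meets $\cO_i$ and misses the other periodic orbit. There is an interior point $e_i=(2,\theta_i)$ of $L_i$ whose vertical segment is mapped into $\cO_i$, and the \emph{Radius Inequality} holds:
\[
r(\sigma_i(e,z))<r(e)\qquad\text{for all } e\in L_i-\{e_i\}.
\]
Let $\mW'$ be the complement of the two images, and $\wmW$ its closure. Identifying each point of $L_i\times[-2,2]$ with its image gives the quotient $\tau\colon\mW\to\mK$. An orbit of the \emph{Kuperberg flow} on $\mK$ follows $\cW$ in $\wmW$, subject to two rules. On reaching $\sigma_i(e,-2)$, it continues from $(e,-2)$. On reaching $(e,2)$ with $e\in L_i$, it continues from $\sigma_i(e,2)$. We identify $e$ with $(e,-2)$. The orbits of $\tau(e_1)$ and $\tau(e_2)$ are the \emph{special orbits}, and $\fM$ is the closure of the orbit of $\tau(\cR\cap\mW')$.

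We use the following facts, which go back to \cite{Kuperberg,Ghys,Matsumoto}. Proofs are given in \cite[Propositions~5.6, 6.7 and 7.1, Theorems~8.1 and 8.2]{HR}.

\begin{prop}\label{prop-known}
Every Kuperberg flow has the following properties.
\begin{enumerate}
\item It has no periodic orbit. It has a unique minimal set $\Sigma$, which is the closure of either special orbit.
\item Let $e=e_1$, or let $e\in L_1\cup L_2$ with $r(e)>2$. Then the orbit of $\tau(e)$ contains the image of every point of $\wmW$ on the forward $\cW$-orbit of $e$.
\item An orbit which crosses $\mK$ leaves it at the point facing its entry point. An orbit which enters $\mK$ with radius $2$ never leaves.
\end{enumerate}
\end{prop}

For $r(e)>2$, let $\cO(e)$ be the $\cW$-orbit from $(e,-2)$ to $(e,2)$. Let $\cO(e_i)$ be the union of the forward orbit of $(e_i,-2)$ and the backward orbit of $(e_i,2)$. We call $e'\in L_j$ a \emph{child} of $e$ if $\sigma_j(e',-2)\in\cO(e)$. In that case $r(e')>r(e)$. Let $\cZ$ be the smallest set which contains $e_1$, $e_2$ and the children of all its members.

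\begin{lemma}\label{lem-upper}
Near $\tau(e_1)$, the intersection of $\Sigma$ with the transversal $\tau(L_1)$ is contained in $\tau(\overline{\cZ})$.
\end{lemma}
\proof
Let $\cN$ be the union of $\cO_1$, $\cO_2$ and the sets $\cO(e)$ for $e\in\cZ$. For $e\in L_j$, the definitions show that if one of the four points $(e,\pm2)$, $\sigma_j(e,\pm2)$ lies in $\cN$, then all four do, and $e\in\cZ$. So $\tau(\cN\cap\wmW)$ is an invariant set which meets $\tau(L_1)$ in $\tau(\cZ\cap L_1)$. It contains $\tau(e_1)$, so its closure contains $\Sigma$. The claim follows by taking closures in a flow box around $\tau(e_1)$.
\endproof

Fix a reference angle $\theta_*$, and write $x=r-2$. A point $(x,y)$ near the origin is a \emph{hit} of $e$ if $(2+x,\theta_*,-1+y)\in\cO(e)$. By symmetry, this is the same as $(2+x,\theta_*,1-y)\in\cO(e)$. Thus $(x,y)$ is a coordinate on a transversal to $\cO_1$, and also on a transversal to $\cO_2$. Take the holonomy of $\cW$ along an arc of $\cO_j$, from this transversal to the face $\sigma_j(L_j)$, and compose it with $\sigma_j^{-1}$. The result is a diffeomorphism $\phi_j$ from a neighborhood of the origin to a neighborhood of $e_j$. Let $2+X_j$ be its radial component. The Radius Inequality becomes
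\begin{equation}\label{eq-radius}
X_j(0,0)=0,\qquad X_j(x,y)>x\quad\text{for }(x,y)\neq(0,0).
\end{equation}

If $(x,y)$ is a hit of $e$, then $\phi_j(x,y)$ is a child of $e$. Conversely, let $e'\in L_j$ be a child of $e\in\cZ$, with $r(e')$ near $2$. Then $2\leq r(\sigma_j(e'))<r(e')$, so by compactness and the Radius Inequality $e'$ is near $e_j$. Hence $e'=\phi_j(x,y)$ for a hit $(x,y)$ of $e$, and this hit tends to the origin as $r(e')\to2$.

\section{Gaps in the special orbit}\label{sec-gaps}

In this section and the next two, only the first insertion is used. Take $\theta_*=\theta_1$, use the coordinates $x$ and $\vt=(\theta-\theta_1)/2\pi$ near $e_1$, and write $\phi_1=(X,\Theta)$. Set
\[
T(x,y)=\frac{\beta(2+x,-1+y)}{2\pi},\qquad G(x,y)=2\pi\,\frac{g}{f}(2+x,-1+y).
\]
Then $T_y=1/G$, and the hits of $(x,\vt)$ are the solutions of $T(x,y)+\vt\in\mZ$, with $y<0$ if $x=0$. The functions $G$ and $h=X-x$ vanish at the origin and are positive elsewhere, so both are $O(x^2+y^2)$.

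Fix a small square around the origin on which $\phi_1$ and $G$ are defined. Let $Z\subset\mR^2$ be the smallest set which contains $(0,0)$, and contains $\phi_1(x,y)$ whenever $(x,y)$ lies in this square and is a hit of a point of $Z$. Then $Z\subset\{x\geq0\}$, and $\vt\to0$ as $x\to0$ in $Z$. By Proposition~\ref{prop-known}, $\tau(Z)\subset\Sigma$.

The function $T$ is smooth on $\{y<0\}$, for either sign of $x$. For a large integer $k$, define
\[
F_k(x,\vt)=\phi_1\bigl(x,Y_k(x,\vt)\bigr),\qquad\text{where } T(x,Y_k)=k-\vt \text{ and } Y_k<0,
\]
wherever such a point $(x,Y_k)$ exists in the square. The map $F_k$ sends the points of $Z$ in its domain into $Z$.

\begin{defn}
Let $a>0$ and $0<w\leq1/2$. A \emph{gap} with \emph{position} $a$ and \emph{width} $w$ is a function $\gamma\colon[-1,1]\to\mR$, with $\gamma(0)=a$ and Lipschitz constant at most $a$, such that $Z$ misses the strip $\{|x-\gamma(\vt)|<wa\}$.
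\end{defn}

\begin{lemma}\label{lem-drift}
There is a constant $C$ such that $w\leq Ca$ for every gap with small position $a$.
\end{lemma}
\proof
Let $(x,\vt)\in Z$, with $x>0$ small. Since $G=O(x^2)$ for $|y|\leq x$, there is a hit with $y=O(x^2)$. It yields a point $(x',\vt')\in Z$ with $0<x'-x=O(x^2)$ and $\vt'=O(x)$.

The hits of $(0,0)$ accumulate at the origin, so $Z$ has a point with $0<x<a$. Starting there, repeat the above step. The increments of $x$ are bounded below, as $h$ is positive away from the origin. The first point with $x\geq a$ has $x=a+O(a^2)$ and $\vt=O(a)$. At this point $|x-\gamma(\vt)|=O(a^2)$, so $wa=O(a^2)$.
\endproof

\begin{prop}\label{prop-renorm}
Assume that the flow has finite order. There are $a_0,w_0>0$ with the following property. If there is a gap with position $a\leq a_0$ and width $w\leq w_0$, then there is a gap with position at most $a/2$ and width $w$.
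\end{prop}

The proof occupies Sections~\ref{sec-scaling} and \ref{sec-flatins}. We first deduce the theorem.

\proof[Proof of Theorem~\ref{thm-finite}]
The $x$-coordinates of the points of $Z$ are dense in $(0,a_0)$. Otherwise some constant function would be a gap, and repeated use of Proposition~\ref{prop-renorm} would contradict Lemma~\ref{lem-drift}.

Let $P=(2,\theta_0,z_0)\in\mW'$ with $|z_0|<1$. The function $a\mapsto\beta(2+a,z_0)$ is continuous for $a>0$. It tends to infinity as $a\to0$, because $G=O(x^2+y^2)$. So there are $a_n\to0$ with $\theta_1+\beta(2+a_n,z_0)\equiv\theta_0$ modulo $2\pi$. Choose $(x_n,\vt_n)\in Z$ with $x_n$ so close to $a_n$ that
\[
x_n\to0,\qquad \beta(2+x_n,z_0)-\beta(2+a_n,z_0)\to0 .
\]
Then $\vt_n\to0$, and the points at height $z_0$ on the corresponding $\cW$-orbits converge to $P$. They eventually lie in the open set $\mW'$, so their images lie in $\Sigma$ by Proposition~\ref{prop-known}(2).

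Thus $\tau(\cR\cap\mW')\subset\Sigma$, and so $\Sigma=\fM$. Finally, $\Sigma$ contains a surface. It has empty interior, since a minimal set with interior is open, and $\mK$ is connected. Hence $\dim\Sigma=2$.
\endproof

\section{Insertions of finite order}\label{sec-scaling}

In this section, we prove Proposition~\ref{prop-renorm} when $y\mapsto X(0,y)$ is not flat at $0$. There are then even integers $m,n\geq2$ and constants $c_0,c_1>0$ with
\[
G(0,y)=c_0y^m+O(|y|^{m+1}),\qquad X(0,y)=c_1y^n+O(|y|^{n+1}).
\]
Let $p\geq n$ be the least real number such that $pi+j\geq m$ for every monomial $x^iy^j$ in the Taylor series of $G$. Let $G_0$ be the sum of the terms of this series with $pi+j=m$. Set $X_0(\xi,Y)=c_1Y^n+\xi$ if $p=n$, and $X_0(\xi,Y)=c_1Y^n$ if $p>n$. As $t\to0$,
\[
G_t(\xi,Y)=t^{-m}G(t^p\xi,tY)\longrightarrow G_0(\xi,Y),\qquad t^{-n}X(t^p\xi,tY)\longrightarrow X_0(\xi,Y),
\]
in the $C^1$ topology on compact sets.

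\begin{lemma}\label{lem-scaling}
There are $\xi_0>0$, a non-constant analytic function $E>0$ on $[-\xi_0,\xi_0]$, and numbers $t_k\to0$ with $t_{k+1}/t_k\to1$, such that the following holds. Write
\[
F_k(t_k^p\xi,\vt)=\bigl(t_k^nE_k(\xi,\vt),\,V_k(\xi,\vt)\bigr).
\]
Then $E_k\to E(\xi)$ and $V_k\to0$ in the $C^1$ topology on $[-\xi_0,\xi_0]\times[-1,1]$.
\end{lemma}
\proof
Fix a small $y_0>0$. By Taylor's formula, $G_x=O(|y|^{m-p})$ when $|x|\leq(2|y|)^p$ and $|y|\leq y_0$. Therefore, for $-y_0/t\leq\eta\leq-1/2$ and $\xi$ small, we have
\[
|\partial_\xi G_t(\xi,\eta)|\leq C|\eta|^m,\qquad G_t(\xi,\eta)\geq c_0|\eta|^m/4 .
\]
Dominated convergence now gives, in the $C^1$ topology near $(0,-1)$,
\[
t^{m-1}T(t^p\xi,tY)=t^{m-1}T(t^p\xi,-y_0)+\int_{-y_0/t}^Y\frac{d\eta}{G_t(\xi,\eta)}
\ \longrightarrow\ T_0(\xi,Y)=\int_{-\infty}^Y\frac{d\eta}{G_0(\xi,\eta)} .
\]
The function $T_0$ is analytic, as $G_0(\xi,\eta)=|\eta|^mG_0(\xi/|\eta|^p,-1)$.

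Define $t_k$ by $k\,t_k^{m-1}=T_0(0,-1)$. Define $Y(\xi)$ near $-1$ by $T_0(\xi,Y(\xi))=T_0(0,-1)$. The implicit function theorem shows that $t_k^{-1}Y_k(t_k^p\xi,\vt)\to Y(\xi)$ in the $C^1$ topology. This gives the stated limits, with $E(\xi)=X_0(\xi,Y(\xi))$.

Suppose that $E$ is constant. Then $T_0$ and $X_0$ have the same level curve through $(0,-1)$. Both functions are weighted homogeneous, so $T_0$ is a constant multiple of $X_0^{(1-m)/n}$ near that point. Differentiating in $Y$ gives an identity of polynomials
\[
\bigl(Y^{n-1}G_0\bigr)^n=c\,X_0^{\,n+m-1},\qquad c\neq0 .
\]
If $p=n$, this fails at $Y=0$. If $p>n$, it shows that $G_0$ does not depend on $\xi$, which contradicts the minimality of $p$.
\endproof

\proof[Proof of Proposition~\ref{prop-renorm} when $X(0,\cdot)$ is not flat]
The zeros of $E'$ are isolated. So we can choose small numbers $\xi_1>0$ and then $w_0>0$ such that
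\[
\xi_1\leq \frac{E(\xi_1)}{4},\qquad 0<|E'|\leq\frac{E(\xi_1)}{2\xi_1}\quad\text{on } J=[(1-2w_0)\xi_1,\,(1+2w_0)\xi_1].
\]
Let $\gamma$ be a gap with position $a$ and width $w\leq w_0$. Below, $o(1)$ refers to $a\to0$, uniformly in $\gamma$ and $w$. Choose $k$ with $t_k^nE(\xi_1)=(1+o(1))a$, and define on $J\times[-1,1]$
\[
S=\frac{t_k^nE_k-\gamma\circ V_k}{a}.
\]
Then $S$ differs from $E(\xi)/E(\xi_1)-1$ by a function whose size and Lipschitz constant are $o(1)$. Hence $\{S=0\}$ is the graph $\xi=\tilde\gamma(\vt)$ of a function $\tilde\gamma=\xi_1+o(1)$, with Lipschitz constant $o(1)$.

The strip $|\xi-\tilde\gamma(\vt)|<w\tilde\gamma(0)$ lies in $J\times[-1,1]$, and on it $|S|\leq(1/2+o(1))w<w$. So $F_k$ maps it into the strip of $\gamma$, and it contains no point of $Z$. Thus $t_k^p\tilde\gamma$ is a gap of width $w$. Since $p\geq n$, its position is at most $(1+o(1))a/4$.
\endproof

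\section{Flat insertions}\label{sec-flatins}

In this section, we prove Proposition~\ref{prop-renorm} when $y\mapsto X(0,y)$ is flat at $0$. We still have $G(0,y)=c_0y^m+O(|y|^{m+1})$ with $c_0>0$. A single map $F_k$ now moves the radius very little, and we pull back gaps by long compositions. Let $Q=[-1,1]^2$. We use the maximum norm on $\mR^2$.

\begin{lemma}\label{lem-nearid}
There is $\mu>0$ such that, for every small $\rho>0$, one of the maps $F_k$ has the following form in the coordinates $(\xi,\vt)=(x/\rho,\vt)$ on $Q$:
\[
\wF_\rho(\xi,\vt)=\bigl(\xi+H(\xi,\vt),\,V(\xi,\vt)\bigr),\qquad H>0,\qquad \|H\|_{C^2}+\|V\|_{C^2}\leq\rho^\mu .
\]
\end{lemma}
\proof
Write $\rho=t^M$, where the integer $M>3m$ will be chosen large in terms of $m$. For $|x|\leq\rho$ and $y\leq-t/2$ we have $G(x,y)\geq ct^m$. So the first and second derivatives of $T$ are $O(t^{-3m})$ there. For $|x|\leq\rho$ and $|y|\leq2t$ we have $G=O(t^2)$.

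Let $k$ be an integer nearest to $T(0,-t)$. These bounds show that $Y_k$ is defined for $|x|\leq\rho$ and $|\vt|\leq1$, and that $Y_k=-t+O(t^2)$. We have $\partial_\vt Y_k=-G$ and $\partial_\vt^2Y_k=GG_y$, both of which are $O(t^2)$. The other first and second derivatives of $Y_k$ are $O(t^{-C})$, where $C$ depends only on $m$. So for $M$ large, the function $Y=Y_k(\rho\xi,\vt)$ has $C^2$ norm $O(t)$ on $Q$. The same then holds for $V=\Theta(\rho\xi,Y)$.

By Taylor's formula, there is a smooth function $h_2$ such that
\[
H=\rho^{-1}h(\rho\xi,Y)=\rho^{-1}h(0,Y)+\xi\,h_x(0,Y)+\rho\,\xi^2h_2(\rho\xi,Y).
\]
This is positive, as $Y\neq0$. Since $h(0,\cdot)$ is flat and $h_x(0,0)=0$, its $C^2$ norm is $O(t)$. Take $\mu=1/(2M)$.
\endproof

Let $\Pi=\operatorname{diag}(1,0)$. The next lemma controls products of matrices near $\Pi$. Its implied constants are absolute.

\begin{lemma}\label{lem-matrix}
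Let $A_l$ and $B_l$ be matrices within distance $\kappa$ of $\Pi$, where $\kappa$ is small. Let $\lambda_l$ be the upper left entry of $A_{l-1}\cdots A_0$, with $\lambda_0=1$. If $i<l$ and $d=\sum_{j=i}^{l-1}\|A_j-B_j\|\leq1$, then
\[
B_{l-1}\cdots B_i=\frac{\lambda_l}{\lambda_i}\bigl(\Pi+O(\kappa+d)\bigr).
\]
\end{lemma}
\proof
For $A=\Pi+O(\kappa)$ and $|u|\leq1$, write $A(1,u)=c\cdot(1,v)$. Then $c=1+O(\kappa)$, $v=O(\kappa)$ and $|\partial v/\partial u|\leq1/2$. Moreover, $\log c$ and $v$ are uniformly Lipschitz in $(A,u)$.

Let $u_j$ be the slope of $A_{j-1}\cdots A_0(1,0)$. Let $u_j'$ be the slope of $B_{j-1}\cdots B_i(1,u_i')$, where $|u_i'|\leq1$. Then
\[
|u_{j+1}-u'_{j+1}|\leq\tfrac12|u_j-u_j'|+O(\|A_j-B_j\|),
\]
so $\sum_j|u_j-u_j'|=O(|u_i-u_i'|+d)$. Multiplying the factors $c$, we obtain
\[
B_{l-1}\cdots B_i(1,u_i')=\frac{\lambda_l}{\lambda_i}\,e^{O(|u_i-u_i'|+d)}\,(1,O(\kappa)).
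\]
Taking $u_i'=0$ gives the first column. For the second, write $B_i(0,1)$ as a combination of $(1,0)$ and $(1,1)$ with coefficients $O(\kappa)$, and apply the last formula with $i+1$ in place of $i$.
\endproof

\proof[Proof of Proposition~\ref{prop-renorm} when $X(0,\cdot)$ is flat]
Let $\gamma$ be a gap with position $a$ and width $w\leq1/2$. Set $\rho=4a$, $\kappa=\rho^\mu$ and $\wF=\wF_\rho$. In the coordinates at scale $\rho$, the strip of $\gamma$ is $\{|S|<w/4\}$, where
\[
S(\xi,\vt)=\xi-\gamma(\vt)/\rho .
\]
The function $\gamma/\rho$ has value $1/4$ at $0$, and Lipschitz constant at most $1/4$. Again $o(1)$ refers to $a\to0$, and is uniform in all other data.

\emph{Step 1: passing to smaller scales.} Set $\rho_j=2^{-j}\rho$, and let $\Psi_j$ be $\wF_{\rho_j}$ followed by $(\xi,\vt)\mapsto(\xi/2,\vt)$. This map sends $Q$ into $Q$. It expresses one of the maps $F_k$, from coordinates at scale $\rho_j$ to coordinates at scale $\rho_{j-1}$. We have $D\Psi_j=\frac12(\Pi+O(\rho_j^\mu))$, and $\sum_j\rho_j^\mu=O(\kappa)$. So the compositions $U_j=\Psi_1\circ\cdots\circ\Psi_j$ satisfy
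\begin{equation}\label{eq-DU}
DU_j=2^{-j}\bigl(\Pi+O(\kappa)\bigr)\quad\text{on } Q,\text{ for all } j\geq1 .
\end{equation}
By compactness, there are points $P_j\in Q$ with $\Psi_j(P_j)=P_{j-1}$ for all $j\geq1$. Their first coordinates satisfy $|\xi(P_{j-1})|\leq(|\xi(P_j)|+\kappa)/2$, so $|P_j|\leq\kappa$ for all $j$. Set $P=P_0$.

\emph{Step 2: a reference orbit.} Let $P^l=\wF^l(P)$ and $\Delta_l=P^{l+1}-P^l$. The first coordinate of $P^l$ increases by an amount which is bounded below, and $|\Delta_l|=O(\kappa)$. Let $n$ be the first index with $S(P^n)\geq-4|\Delta_n|$. It is positive, since $S(P)=-1/4+o(1)$. We have $|S(P^n)-S(P^{n-1})|\leq2|\Delta_{n-1}|$ and $|\Delta_n|\leq2|\Delta_{n-1}|$. Hence $s=-S(P^n)$ satisfies
\[
|\Delta_n|\leq s\leq4|\Delta_n| .
\]
In particular $s>0$ and $s=o(1)$, and $P^0,\dots,P^n$ lie in $[-\kappa,1/3]\times[-\kappa,\kappa]$. The first coordinates of $\Delta_0,\dots,\Delta_n$ are positive, with sum at most $1$. The second coordinate of $\Delta_{l+1}$ is $O(\kappa)|\Delta_l|$. Therefore
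\begin{equation}\label{eq-sum}
\sum_{l=0}^n|\Delta_l|\leq2 .
\end{equation}

Let $A_l=D\wF(P^l)$, define $\lambda_l$ as in Lemma~\ref{lem-matrix}, and set $\e=s/\lambda_n$. We have $\Delta_{l+1}=B_l\Delta_l$, where $B_l$ is the mean of $D\wF$ on the segment from $P^l$ to $P^{l+1}$. By \eqref{eq-sum}, $\sum_l\|A_l-B_l\|=O(\kappa)$. Lemma~\ref{lem-matrix} then gives $|\Delta_n|\leq2(\lambda_n/\lambda_l)|\Delta_l|$, so
\begin{equation}\label{eq-kopell}
\e\lambda_l\leq8|\Delta_l|\qquad\text{for } 0\leq l\leq n .
\end{equation}
Taking $l=0$ shows that $\e=o(1)$.

\emph{Step 3: distortion.} Let $|P'-P|\leq16\e$. We claim that
\[
|\wF^l(P')-P^l|\leq32\e\lambda_l\qquad\text{for } 0\leq l\leq n .
\]
Suppose this holds for all indices less than $l$. By \eqref{eq-kopell} and \eqref{eq-sum}, the distances at these indices are $o(1)$ and have sum at most $512$. So the points stay in $Q$. Apply Lemma~\ref{lem-matrix} to the means of $D\wF$ on the segments joining the two orbits. Here $d=O(\kappa)$, and the claim at index $l$ follows. A further application of the lemma, to the matrices $D\wF(\wF^l(P'))$, gives
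\begin{equation}\label{eq-DF}
D\wF^n(P')=\lambda_n\bigl(\Pi+o(1)\bigr).
\end{equation}

\emph{Step 4: the new gap.} Choose $j$ with $4\e\leq2^{-j}<8\e$. By \eqref{eq-DU}, $U_j(Q)$ lies in the ball of radius $16\e$ about $P$. So $U=\wF^n\circ U_j$ is defined on $Q$. By \eqref{eq-DU} and \eqref{eq-DF},
\[
DU=\lambda\bigl(\Pi+o(1)\bigr),\qquad\text{where }\lambda=2^{-j}\lambda_n\in[4s,8s).
\]
Since $S(U(P_j))=-s$ and $|P_j|\leq\kappa$, the function $\lambda^{-1}S\circ U$ differs from $\xi-s/\lambda$ by a function whose size and Lipschitz constant are $o(1)$. Its zero set is therefore the graph of a function $\tilde\gamma=s/\lambda+o(1)$, with Lipschitz constant $o(1)$. Note that $1/8<s/\lambda\leq1/4$.

The strip $|\xi-\tilde\gamma(\vt)|<w\tilde\gamma(0)$ lies in $Q$. On it, $|S\circ U|\leq2\lambda w<w/4$, because $\lambda=o(1)$. As $U$ represents a composition of maps $F_k$, this strip contains no point of $Z$. Thus $\rho_j\tilde\gamma$ is a gap of width $w$. Its position is at most $8\e\rho=o(a)$.
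\endproof

This completes the proof of Theorem~\ref{thm-finite}.

\section{A flat Kuperberg plug}\label{sec-model}

In this section, we construct the plugs of Theorem~\ref{thm-flat}. The symbols $X$, $G$ and $T$ keep their roles, but now denote explicit functions which we realize afterwards.

The radii of $\cZ$ will stay near the points where $N(x)=e^{1/x^2}$ is an integer. Three features achieve this. Below a narrow central zone, we arrange that $T=N(X)$, so a hit there produces a child for which $N$ is nearly an integer. Inside the zone, a child has its value of $N$ lowered by exactly $1$. Finally, the flow is slowed down inside the zone so that the total crossing time is nearly an integer, which controls the hits above the zone.

Fix an integer $q\geq1$ and a sequence $p_n\in[0,1/100]$. All statements concern a sufficiently small neighborhood of the origin, and the constants $C$ may depend on the order of the derivative considered. A function on a subset of $\{x>0\}$ is \emph{tame} if it and each of its derivatives are $O(x^{-C})$.

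For $x>0$ set
\[
N(x)=e^{1/x^2},\qquad \delta(x)=-\frac{1}{N'(x)}=\frac{x^3}{2}\,e^{-1/x^2},\qquad \nu(x)=e^{-1/x},\qquad b(x)=\frac{\delta(x)}{\nu(x)} .
\]
Extend $\delta$, $\nu$ and $b$ by zero to $x\leq0$. Let $h_0(y)=e^{-1/y^2}$, and define
\[
X_o(x,y)=x+b(x)\Bigl(|y|-\frac x2\Bigr)+h_0(y),\qquad D=b(x)+h_0'(|y|),\qquad G_o=\frac{\delta(X_o)}{D}.
\]
These functions are smooth for $y\neq0$. Where $X_o>0$, set $N_o=N(X_o)$. Then $\partial_yN_o=1/G_o$ for $y<0$, and $\partial_yN_o=-1/G_o$ for $y>0$.

We first define the radius function. Let $\chi\colon\mR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2/3]$ and to $1$ on $[-1/3,\infty)$. For $x>0$, define $x^+$ by $N(x^+)=N(x)-1$, and let $s=N_o(x,y)-N(x)$. Set
\begin{equation}\label{eq-X}
X=\begin{cases}\chi(s)\,x^++(1-\chi(s))\,X_o&\text{if } x>0,\\ X_o+\nu(-x)&\text{if } x\leq0.\end{cases}
\end{equation}

\begin{lemma}\label{lem-X}
The function $X-x$ is smooth, flat at the origin, and positive elsewhere. For $x>0$ and $|y|\leq x/2$ we have $\chi(s)=1$, and so $X=x^+$.
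\end{lemma}
\proof
Positivity is clear for $x\leq0$. For $x>0$ we have $x^+>x$, and $\chi(s)<1$ implies $X_o>x$.

The formula $x^+=x\bigl(1+x^2\log(1-e^{-1/x^2})\bigr)^{-1/2}$ shows that $x^+-x\sim\delta(x)$, and that its derivatives are $O(x^{-C}e^{-1/x^2})$. If $|y|\leq x/2$, then $X_o\leq x+e^{-4/x^2}$, so $s\geq-1/3$ and $X=x^+$. If $x>0$ and $|y|\geq3x/5$, then $X_o\geq x+xb(x)/10>x^+$, so $X=X_o$. It follows that $X$ is smooth away from the origin. It also follows that all derivatives of $X-x$ tend to $0$ at the origin, outside the sector $x/2\leq|y|\leq3x/5$.

In this sector, $X_o-x$ and its derivatives are $O(e^{-1/x^2+C/x})$. The identity
\[
s=(X_o-x)\int_0^1N'\bigl(x+u(X_o-x)\bigr)\,du
\]
then shows that the derivatives of $s$ are $O(e^{C/x})$. By \eqref{eq-X}, $X-x$ and its derivatives are $O(e^{-1/x^2+C/x})$ in the sector. So all derivatives of $X-x$ tend to $0$ at the origin, which proves the lemma.
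\endproof

We next define the vertical speed. On the sector $x/8\leq|y|\leq2x$ we have $X_o-x=O(e^{-1/(4x^2)})$, so $\delta(X_o)/\delta(x)$ is tame and tends to $1$. Each derivative of $D$ is $O(x^{-C}D)$ there. So $b/D$ is tame, and it tends to $1$ where $|y|\leq x/4$. Consequently,
\begin{equation}\label{eq-Go}
\frac{G_o}{\nu}=\frac{\delta(X_o)}{\delta(x)}\cdot\frac bD\quad\text{is tame for } \frac x8\leq|y|\leq2x,\text{ and tends to $1$ for }\frac x8\leq|y|\leq\frac x4 .
\end{equation}
Let $c\colon\mR\to[0,1]$ be smooth and even, equal to $1$ on $[-1/8,1/8]$ and supported in $(-1/4,1/4)$. Define
\[
R(x)=2N_o(x,x/4)+\int_{-x/4}^{x/4}\frac{1-c(y/x)}{G_o(x,y)}\,dy,\qquad I(\e)=\int_{\mR}\frac{c(t)}{t^2+\e^2}\,dt .
\]
By \eqref{eq-Go}, $R$ and its derivatives are $O(N(x)^2)$. The difference $\pi/\e-I(\e)=\int(1-c(t))(t^2+\e^2)^{-1}dt$ is smooth at $\e=0$. Hence $\e\mapsto1/I(\e)$ extends to a local diffeomorphism fixing $0$.

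Using a fixed smooth step function, choose a smooth function $\Lambda$ on $[0,\infty)$ which is comparable to $2^u$, has all derivatives $O(2^u)$, and satisfies
\[
\Lambda(u)=q2^n+p_n\qquad\text{for } |u-n|\leq1/4 .
\]
For small $x>0$, define $\e(x)>0$ by
\begin{equation}\label{eq-eps}
\frac{1}{I(\e(x))}=\frac{x}{\nu(x)\bigl(\Lambda(N(x))-R(x)\bigr)} .
\end{equation}
The right side and its derivatives are $O(2^{-N}N^C)$, so $\e(x)$ is flat at $0$. On the intervals where $|N(x)-n|\leq1/4$, the term $\Lambda(N(x))$ is constant, and logarithmic differentiation gives
\begin{equation}\label{eq-epsprime}
|\e'(x)|/\e(x)=O(x^{-2}).
\end{equation}

Outside the \emph{central zone} $\{x>0,\ |y|\leq x/4\}$, set $G=G_o+\nu(-x)$. Here $G_o$ is taken to be $0$ on the negative $x$-axis, near which it vanishes identically. In the central zone, write $t=y/x$ and set
\begin{equation}\label{eq-G}
\frac1G=\frac{1-c(t)}{G_o}+\frac{c(t)}{\nu(x)\bigl(t^2+\e(x)^2\bigr)} .
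\end{equation}

\begin{lemma}\label{lem-G}
The function $G$ is smooth, flat at the origin, and positive elsewhere.
\end{lemma}
\proof
Smoothness and positivity away from the origin follow from the formulas. We show that all derivatives tend to $0$ at the origin.

For $|t|\leq1/8$ we have $G/\nu=t^2+\e^2$, which is tame. For $1/8\leq|t|\leq1/4$, the function $\nu/G$ is tame and bounded below, by \eqref{eq-Go} and \eqref{eq-G}. Using \eqref{eq-Go} again, $G/\nu$ is tame on the whole sector $|y|\leq2x$. This suffices there, as $\nu$ is flat.

Now let $|y|\geq2x$ and $y\neq0$; this includes $x\leq0$. Then $X_o\leq3|y|/5$, so $\delta(X_o)$ and its derivatives are $O(e^{-2/y^2})$. Also $D\geq e^{-1/y^2}$, and each derivative of $D$ is $O(|y|^{-C}D)$. Hence $G_o$ and its derivatives are $O(|y|^{-C}e^{-1/y^2})$.
\endproof

For $x>0$, and for $x=0$ and $y<0$, let $T(x,y)$ be the primitive of $1/G$ in $y$ which equals $N_o$ for $y\leq-x/4$. Since $G$ is even in $y$, equations \eqref{eq-eps} and \eqref{eq-G} give $T(x,y)+T(x,-y)=\Lambda(N(x))$. Thus
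\begin{equation}\label{eq-T}
T=N_o\ \text{ for } y\leq-x/4,\qquad T=\Lambda(N(x))-N_o\ \text{ for } y\geq x/4>0 .
\end{equation}

\begin{prop}\label{prop-realize}
There is an integer $q\geq1$ such that, for every sequence $(p_n)$, some Kuperberg plug has the following properties for a suitable reference angle $\theta_*$.
\begin{enumerate}
\item $X_1=X_2=X$ near the origin.
\item Near each $e_i$ there are coordinates $(x,\vt)$, centered at $e_i$ and with $x=r-2$, in which every hit $(x,y)$ of $(x,\vt)$ satisfies $T(x,y)+\vt\in\mZ$.
\item Near $e_1$, the hits are exactly the solutions of $T(x,y)+\vt\in q\mZ$. The orbit of $(x,\vt)$ reaches height $-1+y$ at the angle $\theta_*+\frac{2\pi}{q}(\vt+T(x,y))$.
\end{enumerate}
\end{prop}
\proof
Start with a Kuperberg plug as in \cite{HR}, so that $f=1$ near $(2,-1)$. Precompose $\sigma_2$ with a diffeomorphism of $L_2$ which preserves $r$, is supported near $e_2$, and moves $e_2$ slightly. In this way we arrange that $\theta_2-\theta_1\in\frac{2\pi}{q}\mZ$ for some $q$.

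Let $\psi_\rho(x,y)=\psi(x/\rho,y/\rho)$, where $\psi$ is a bump function with values in $[0,1]$ which equals $1$ near the origin. Near $(2,-1)$, replace $g$ by $(1-\psi_\rho)g+\psi_\rho\,qG/2\pi$, and make the symmetric change near $(2,1)$. Both $g$ and $G$ vanish to second order, so the change is $O(\rho)$ in the $C^1$ norm. The new field is again a Wilson field.

Each point $\sigma_i(e,z)$ is obtained by flowing $\sigma_i(e,-2)$ for a certain time. Keep the maps $\sigma_i(\cdot,-2)$ and these times, but use the new field. This changes $\sigma_i$ by a $C^1$-small amount, and only near $\{e_i\}\times[-2,2]$. For small $\rho$, the new maps are embeddings which satisfy (K1)--(K8).

Near the origin we now have
\[
\beta(2+x,-1+y)=\beta_0(x)+\frac{2\pi}{q}\,T(x,y)
\]
for a smooth function $\beta_0$. Take $\theta_*=\theta_1+\beta_0(0)$, and near $e_i$ set
\[
\vt=\frac{q}{2\pi}\bigl(\theta-\theta_i+\beta_0(x)-\beta_0(0)\bigr).
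\]
This gives (2) and (3).

Finally, let $\tilde\phi_j$ be obtained from $\phi_j$ by replacing $X_j$ with $(1-\psi_{\rho'})X_j+\psi_{\rho'}X$, where $\rho'$ is small. Since $X-X_j=O(x^2+y^2)$, the map $\tilde\phi_j$ is $C^1$-close to $\phi_j$. So $\phi_j\circ\tilde\phi_j^{-1}$ extends by the identity to a diffeomorphism of $L_j$ which fixes $e_j$. Precomposing $\sigma_j$ with this diffeomorphism replaces $\phi_j$ by $\tilde\phi_j$. Inequality \eqref{eq-radius} is preserved under convex combinations, so the Radius Inequality still holds. This gives (1).
\endproof

\section{The minimal set of the flat plug}\label{sec-minimal}

In this section, the plug is that of Proposition~\ref{prop-realize}. Set $\bar p=\sup_n p_n$ and
\[
\eta(a)=\sup\{|\vt(e)| : e\in\cZ,\ x(e)<2a\}.
\]
By the last paragraph of Section~\ref{sec-plug}, $\eta(a)\to0$ as $a\to0$. We consider only small $a$, for which $\eta(a)\leq1/100$.

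\begin{lemma}\label{lem-lattice}
Every point of $\overline{\cZ}$ with $0<x\leq a$ satisfies $|\vt|\leq\eta(a)$ and $\operatorname{dist}(N(x),\mZ)\leq\eta(a)+\bar p$.
\end{lemma}
\proof
It suffices to prove the second inequality for the points of $\cZ$ with $0<x<2a$. We use induction on the number of generations. Such a point is $\phi_j(x',y)$, where $(x',y)$ is a hit of a point $(x',\vt')\in\cZ$ with $x'<x$. So $x=X(x',y)$, $|\vt'|\leq\eta(a)$, and $T(x',y)\equiv-\vt'$ modulo $1$.

If $x'=0$, then $\vt'=0$ and $y<0$, so $N(x)=T(0,y)$ is an integer. If $x'>0$, then by induction $N(x')$ is within $\eta(a)+\bar p\leq1/50$ of an integer $n$. In the central zone we have $N(x)=N(x')-1$, and the claim follows. Outside it, \eqref{eq-T} gives, modulo $1$,
\begin{equation}\label{eq-phase}
N_o(x',y)\equiv-\vt'\ \text{ if } y<0,\qquad N_o(x',y)\equiv p_n+\vt'\ \text{ if } y>0 .
\end{equation}
So $s=N_o(x',y)-N(x')$ is within $1/25$ of an integer, and $\chi(s)$ is $0$ or $1$. Hence $N(x)$ equals $N_o(x',y)$ or $N(x')-1$, and the claim follows in both cases.
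\endproof

Let $J_n=\{x>0 : |N(x)-n|\leq1/50\}$. These disjoint intervals accumulate only at $0$. By Lemma~\ref{lem-lattice}, they contain all small positive values of $x$ on $\overline{\cZ}$.

\proof[Proof of Theorem~\ref{thm-flat}(2)]
Choose a sequence $(p_n)$ which is dense in $[0,1/100]$. The set $\fM$ contains $\tau(\phi_1(0,y))$ for all small $y\geq0$, since these points come from the Reeb cylinder. Their $x$-coordinates $X(0,y)$ fill an interval starting at $0$. By Lemmas~\ref{lem-upper} and \ref{lem-lattice}, $\Sigma\neq\fM$.

The point $e_1$ has children $\phi_1(0,y)$ whose values of $N$ are arbitrarily large integers. Every point near $e_1$ with $x>0$ has hits in the central zone, and the corresponding children have $N$ lowered by $1$. So for every large $n$ there is a point $(x_n,\vt_n)$ near $e_1$, with image in $\Sigma$, such that $N(x_n)=n$. Moreover $\vt_n\to0$.

Fix a small $y>0$. By \eqref{eq-T} and Proposition~\ref{prop-realize}(3), the $\cW$-orbit of $(x_n,\vt_n)$ reaches height $-1+y$ at the angle
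\[
\theta_*+\frac{2\pi}{q}\bigl(p_n-N_o(0,y)\bigr)+o(1)\qquad\text{modulo } 2\pi .
\]
As $y$ varies, the limit points fill a band in $\cR$ with non-empty interior. This band spirals towards $\cO_1$, so its interior meets $\mW'$. By Proposition~\ref{prop-known}(2), $\Sigma$ contains a surface. As in Section~\ref{sec-gaps}, it follows that $\dim\Sigma=2$.
\endproof

From now on, we take $p_n=0$ for all $n$. One further estimate is needed.

\begin{lemma}\label{lem-twist}
As $n\to\infty$, we have $\delta(x)\,G\,|T_x|\to0$, uniformly for $x\in J_n$ and $y$ in a fixed neighborhood of $0$.
\end{lemma}
\proof
Since $\Lambda(N(x))$ is constant on $J_n$, we may assume by symmetry that $y\leq0$. For $y\leq-x/4$ we have $|T_x|\leq2/\delta(X_o)$. Therefore $\delta(x)G|T_x|\leq2\delta(x)/D\leq2\nu(x)$.

For $-x/4\leq y\leq0$ we have
\[
T_x(x,y)=(\partial_xN_o)(x,-x/4)-\int_{-x/4}^y\frac{G_x}{G^2}(x,u)\,du .
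\]
In the central zone, $G$ is comparable to $\nu(x)(t^2+\e^2)$. So $G=O(\nu)$, and $G(x,y)\leq CG(x,u)$ for $-x/4\leq u\leq y\leq 0$. Also $|G_x|/G=O(x^{-C})$ on $J_n$. This follows from \eqref{eq-epsprime} for $|t|\leq1/8$, and from tameness for $1/8\leq|t|\leq1/4$. The first term in $T_x$ is $O(1/\delta(x))$. Hence $\delta G|T_x|=O(\nu+\delta x^{-C})$.
\endproof

\begin{prop}\label{prop-cantor}
For small $a$, the set $\overline{\cZ}\cap\{x\leq a\}$ is totally disconnected.
\end{prop}
\proof
Suppose that it contains a connected set $K$ with more than one point. The only points of $\overline{\cZ}$ with $x=0$ are $e_1$ and $e_2$. So $K$ lies in a box
\[
B_n=\{x\in J_n,\ |\vt|\leq1/50\}
\]
near one of the points $e_j$. On such a box we measure distances by $\max\{|\Delta N|,|\Delta\vt|\}$. We will find a connected set $K'\subset\overline{\cZ}$, in a box $B_{n'}$ with $n'>n$, such that $\operatorname{diam}K'\geq\operatorname{diam}K$. This can then be repeated indefinitely. But by Lemma~\ref{lem-lattice} with $\bar p=0$, the diameter of $\overline{\cZ}\cap B_n$ tends to $0$ as $n\to\infty$, which is a contradiction.

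The set $\widetilde K=\phi_j^{-1}(K)$ is connected, and consists of limits of hits of points of $\cZ$. So it lies in $\{x=0\}$, or in $\{x\in J_{n'}\}$ for some $n'$. In the first case, \eqref{eq-phase} and the fact that $\eta\to0$ show that $N_o(0,y)\in\mZ$ at each point of $\widetilde K$ with $y\neq0$. Then $\widetilde K$ is countable, which is impossible.

In the second case, send each $(x,y)\in\widetilde K$ to the entry point of the $\cW$-orbit through $(2+x,\theta_*,-1+y)$. This map is continuous, as $x>0$. Its image $K'$ is a connected subset of $\overline{\cZ}$, so it lies in a box $B_{n'}$ near one of the points $e_i$. Let $\vt$ denote the second coordinate of the entry point. The function $T+\vt$ is continuous and integer valued on $\widetilde K$, so it is a constant $k$. Thus $K=F(K')$, where
\[
F(x,\vt)=\phi_j\bigl(x,Y(x,\vt)\bigr),\qquad T(x,Y)=k-\vt .
\]
We have $|\partial Y/\partial\vt|=G$ and $|\partial Y/\partial N|=\delta G|T_x|$. By Lemma~\ref{lem-twist}, both are as small as we wish when $a$ is small. It follows that $Y$ is defined on all of $B_{n'}$. Since $|dx/dN|=\delta$ is small as well, the $\vt$-component of $F$ has Lipschitz constant less than $1$.

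The computation in Lemma~\ref{lem-lattice} shows that $\chi(s)\in\{0,1\}$ at $(x,Y(x,\vt))$, for every $(x,\vt)\in B_{n'}$. So $\chi(s)$ is constant on the box. If it is $1$, then $N\circ F=N-1$. If it is $0$, then $|Y|>x/2$ and $Y$ has constant sign, so \eqref{eq-T} shows that $N\circ F$ equals $\pm\vt$ plus a constant. In both cases $F$ does not increase distances, and it lowers $N$ by at least $2/3$. Hence $\operatorname{diam}K\leq\operatorname{diam}K'$ and $n'>n$, as required.
\endproof

\proof[Proof of Theorem~\ref{thm-flat}(1)]
By Lemma~\ref{lem-upper} and Proposition~\ref{prop-cantor}, the point $\tau(e_1)$ has a closed neighborhood in $\Sigma$ which is the product of an interval with a compact totally disconnected set. By minimality, the interiors of finitely many translates of this neighborhood under the flow cover $\Sigma$. So $\Sigma$ has the stated local form, and has dimension one.
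\endproof

\proof[Proof of Corollary~\ref{cor-global}]
By Wilson's theorem \cite{Wilson}, the manifold has a smooth flow without fixed points which has finitely many minimal sets, all of them periodic orbits. Insert a copy of the plug of Theorem~\ref{thm-flat}(1) on each of these orbits, so that the orbit enters the plug with radius $2$. Let $\Sigma'$ be a minimal set of the new flow. If some forward orbit in $\Sigma'$ is trapped in a plug, then $\Sigma'$ is the minimal set of that plug.

Otherwise, by Proposition~\ref{prop-known}(3), a forward orbit in $\Sigma'$ agrees outside the plugs with a forward orbit of the original flow. The latter accumulates on one of the original periodic orbits. So $\Sigma'$ contains a point of that periodic orbit just before it enters its plug. The new orbit of this point is trapped, which is a contradiction.

Thus every minimal set is a copy of $\Sigma$. It has dimension one and is not a periodic orbit.
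\endproof

\begin{thebibliography}{99}

\bibitem{BD} C.~Bonatti and L.~J.~D\'{\i}az, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. (2) \textbf{143} (1996), 357--396.

\bibitem{Ghys} \'E.~Ghys, \emph{Construction de champs de vecteurs sans orbite p\'eriodique (d'apr\`es Krystyna Kuperberg)}, S\'eminaire Bourbaki, Exp.~785, Ast\'erisque \textbf{227} (1995), 283--307.

\bibitem{Harrison} J.~Harrison, \emph{$C^2$ counterexamples to the Seifert conjecture}, Topology \textbf{27} (1988), 249--278.

\bibitem{HR} S.~Hurder and A.~Rechtman, \emph{The dynamics of generic Kuperberg flows}, Ast\'erisque \textbf{377} (2016); arXiv:1306.5025.

\bibitem{Dreams} S.~Hurder and A.~Rechtman, \emph{Kuperberg dreams}, Celebratio Mathematica; arXiv:2112.04281.

\bibitem{Ingebretson} D.~Ingebretson, \emph{Hausdorff dimension of Kuperberg minimal sets}, arXiv:1801.04034.

\bibitem{KK} G.~Kuperberg and K.~Kuperberg, \emph{Generalized counterexamples to the Seifert conjecture}, Ann. of Math. (2) \textbf{144} (1996); arXiv:math/9802040.

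\bibitem{Kuperberg} K.~Kuperberg, \emph{A smooth counterexample to the Seifert conjecture}, Ann. of Math. (2) \textbf{140} (1994), 723--732.

\bibitem{Matsumoto} S.~Matsumoto, \emph{K.~M.~Kuperberg's $C^\infty$ counterexample to the Seifert conjecture}, S\=ugaku \textbf{47} (1995), 38--45.

\bibitem{Navas} A.~Navas, \emph{Groups of circle diffeomorphisms}, University of Chicago Press, 2011.

\bibitem{Schweitzer} P.~A.~Schweitzer, \emph{Counterexamples to the Seifert conjecture and opening closed leaves of foliations}, Ann. of Math. (2) \textbf{100} (1974), 386--400.

\bibitem{Seifert} H.~Seifert, \emph{Closed integral curves in $3$-space and isotopic two-dimensional deformations}, Proc. Amer. Math. Soc. \textbf{1} (1950), 287--302.

\bibitem{Wilson} F.~W.~Wilson, Jr., \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. (2) \textbf{84} (1966), 529--536.

\end{thebibliography}

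\end{document}
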